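\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,framed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fam}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\runin}[1]{\par\medskip\noindent\textbf{\textit{#1}}\quad}

\begin{document}

\title{Optimal-Time Pattern Matching Is Impossible in Compact Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A text $T\in[0\dd\sigma)^n$ occupies $n\log\sigma$ bits, and a packed pattern of length $m$ can be read in $\Oh(1+m/\log_\sigma n)$ time. An ideal text index would match both quantities up to constant factors. Since the work of Grossi and Vitter (STOC 2000), indexes of $\Oh(n\log\sigma)$ bits have come within an additive $\Oh(\log_\sigma^{\epsilon}n)$ of this query time. Kempa and Kociumaka (2026) recently decided which of the two underlying primitives can run in constant time in this space: inverse suffix array access can, and suffix array access cannot. The question for pattern matching itself remained open.

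We prove that the ideal index does not exist. Every $\Oh(n\log\sigma)$-bit data structure needs $\Omega(\log\log\log_\sigma n)$ cell probes just to decide whether a pattern fitting in $\Oh(1)$ machine words occurs in the text. Consequently, optimal space and optimal time can be achieved together if and only if $\sigma\ge n^{\Omega(1)}$. The bound is unconditional, allows arbitrary encodings of the text, holds for Las Vegas and high-probability Monte Carlo queries, and applies to almost all texts.

For binary texts, the same proof shows that optimal query time requires $n(\log\log n)^{\Omega(1)}$ bits. We complement this with an optimal-time index that uses $\Oh(n\log\log n)$ bits on almost all binary texts. Thus, on such texts, the space overhead of optimal-time pattern matching is $(\log\log n)^{\Theta(1)}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $T$ be a text of length $n$ over the alphabet $[0\dd\sigma)$, where $2\le\sigma\le n$. A \emph{text index} is a data structure that stores $T$ and answers queries about patterns $P\in[0\dd\sigma)^m$. An \emph{existence query} asks whether $P$ occurs in $T$, and a \emph{counting query} asks how many times it occurs. We write
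\[
  \ell:=\log_\sigma n
\]
throughout. A machine word of $\Theta(\log n)$ bits holds $\Theta(\ell)$ symbols.

An index has two natural benchmarks. It is \emph{compact} if it uses $\Oh(n\log\sigma)$ bits, the size of the text. It has \emph{optimal query time} if it answers in $\Oh(1+m/\ell)$ time, the time needed to read the pattern. Each benchmark can be met alone. Suffix trees~\cite{Wei73}, suitably augmented, achieve optimal query time in $\Oh(n\log n)$ bits~\cite{NN17}. The Compressed Suffix Array~\cite{GV05} and the FM-index~\cite{FM05} are compact. For every fixed $\epsilon>0$, the index of Grossi and Vitter~\cite{GV05} counts occurrences in $\Oh(m/\ell+\ell^{\epsilon})$ time. It is therefore optimal in both measures for long patterns, but not for patterns of a few machine words.

The additive term reflects the cost of accessing a compressed suffix array, and this cost has recently become better understood. Improving on Thankachan~\cite{Tha26}, Kempa and Kociumaka~\cite{KK26isa} showed that the inverse suffix array can be accessed in constant time in compact space. They also proved that access to the suffix array of a binary text in compact space takes $\Omega(\log\log n/\log\log\log n)$ time~\cite{KK26sa}. Neither result decides the complexity of pattern matching. A suffix array query returns $\log n$ bits, whereas an existence query returns one bit, and an index is free to avoid suffix arrays altogether.

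\begin{framed}
\noindent\textbf{Question 1.} Can a compact index answer existence queries in optimal time?

\smallskip
\noindent\textbf{Question 2.} If not, how much extra space does optimal query time require?
\end{framed}

\subparagraph*{Earlier Lower Bounds}
The lower bounds for substring search of Demaine and L\'opez-Ortiz~\cite{DL03} and of G\'al and Miltersen~\cite{GM07} assume that the text is stored verbatim. They trade query time against the number of additional bits. Golynski~\cite{Gol09} allows arbitrary encodings, but also needs the redundancy to be small. None of these results gives a superconstant number of word probes when the index may be a constant factor larger than the text.

Predecessor lower bounds~\cite{PT06} concern the rank of a query among the keys, and they persist under polylogarithmic space overhead. No such bound can hold here: hashing all $\Oh(n\ell)$ substrings of length $\Oh(\ell)$ answers existence queries for patterns of that length in constant time. To our knowledge, no superconstant lower bound was known for existence or counting queries in compact space.

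\paragraph{Our Results}
We answer Question~1 for every alphabet size. For almost all binary texts, we answer Question~2 up to a polynomial in the overhead factor.

\medskip\noindent\underline{The lower bound.}\quad
Our main result is the following tradeoff.

\begin{theorem}[Lower bound for pattern matching]\label{th:main}
Let $\ell=\log_\sigma n$ be at least a sufficiently large constant, and let $C\ge1$ and $t\ge 1$. In the cell-probe model with $\Oh(\log n)$-bit cells, consider an index that uses at most $Cn\log\sigma$ bits and answers existence queries for patterns of length at most $2\lceil\ell\rceil$ with at most $t$ probes. Then
\[
  t\cdot\log(16C)\;\ge\;\log\log\ell-3\log\log\log\ell-4 .
\]
This holds even if the index is only required to work for a $1/\ell$ fraction of all texts. It also holds for randomized indexes that accept each occurring pattern with probability at least $3/4$ and each absent pattern with probability at most $1/n$.
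\end{theorem}

The memory may contain any function of the text, computation is free, and so is reading the pattern. Two special cases answer the questions above.
\begin{itemize}[nosep,topsep=1ex]
\item A compact index needs $\Omega(\log\log\log_\sigma n)$ time for patterns that can be read in $\Oh(1)$ time.
\item An index with optimal query time needs $n\log\sigma\cdot(\log\log_\sigma n)^{\Omega(1)}$ bits. The exponent is $1/t-o(1)$ if the index makes $t=\Oh(1)$ probes on these patterns.
\end{itemize}
The same bounds follow for every query whose answer reveals whether the pattern occurs. This includes counting, reporting one occurrence, and computing the suffix array interval of the pattern.

\begin{corollary}[Dichotomy]\label{cor:dichotomy}
Let $\sigma=\sigma(n)$ satisfy $2\le\sigma\le n$. A compact index with optimal query time for existence queries exists if and only if $\log_\sigma n=\Oh(1)$.
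\end{corollary}

\noindent\underline{The upper bound.}\quad
On the texts for which it is proved, the space bound for optimal query time is tight up to the exponent.

\begin{theorem}[Optimal query time for almost all texts]\label{th:upper}
In the word RAM model, there is an index that, for all but an $\Oh(1/\log n)$ fraction of the texts $T\in\{0,1\}^n$, uses $\Oh(n\log\log n)$ bits and answers every counting query deterministically in $\Oh(1+m/\log n)$ time.
\end{theorem}

Table~\ref{tab:results} lists these bounds next to the previous ones. Two gaps remain. In compact space, the additive term is now known to lie between $\Omega(\log\log\ell)$ and $\Oh(\ell^{\epsilon})$, and we do not determine it further. We also do not know whether Theorem~\ref{th:upper} extends to all texts.

\begin{table}[t]
\centering\small
\caption{Bounds for existence and counting queries. Here $\ell=\log_\sigma n$, and $\epsilon>0$ is any constant.}\label{tab:results}
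\medskip
\begin{tabular}{llll}
\toprule
Space (in bits) & Query time & Texts & Reference\\
\midrule
\multicolumn{4}{c}{\emph{Previous results}}\\
\midrule
$\Oh(n\log n)$ & $\Oh(1+m/\ell)$ & all & \cite{NN17}\\
$\Oh(n\log\sigma)$ & $\Oh(m/\ell+\ell^{\epsilon})$ & all & \cite{GV05}\\
\midrule
\multicolumn{4}{c}{\emph{This paper}}\\
\midrule
$\Oh(n\log\sigma)$ & $\Omega(\log\log\ell)$ needed at $m=\Theta(\ell)$ & almost all & Theorem~\ref{th:main}\\
$n\log\sigma\cdot(\log\ell)^{\Omega(1)}$ needed & $\Oh(1+m/\ell)$ & almost all & Theorem~\ref{th:main}\\
$\Oh(n\log\log n)$ & $\Oh(1+m/\ell)$ & almost all, $\sigma=2$ & Theorem~\ref{th:upper}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Organization}
Section~\ref{sec:overview} outlines both proofs and relates them to earlier techniques. Section~\ref{sec:prelim} fixes the notation and the models. Section~\ref{sec:lower} proves Theorem~\ref{th:main} and Corollary~\ref{cor:dichotomy}, and Section~\ref{sec:upper} proves Theorem~\ref{th:upper}.

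\section{Technical Overview}\label{sec:overview}

Let $k:=\lceil\ell\rceil$. In a random text, a substring of length $k$ typically has $\Oh(1)$ occurrences. Learning that a string of length $k+d$ occurs in the text therefore reveals about $d$ symbols. We call $d$ the \emph{scale} of such a query.

\subsection{One Table per Scale}

Take a binary text and a scale $d$ between $\Theta(\log\log n)$ and $\Theta(\log n)$. We choose $\Oh(n/d)$ text positions as \emph{anchors}, using a rule that can also be evaluated on the pattern. We store the strings of length $k+d$ starting at the anchors, each with $\Oh(d)$ surrounding symbols. These strings form a fairly dense subset of $\{0,1\}^{k+d}$, so a succinct dictionary spends only $\Oh(d)$ bits on each. One lookup then answers almost every query of scale $\Theta(d)$.

This costs $\Oh(n)$ bits per scale, and there are $\Oh(\log\log n)$ scales. Each table is essentially another copy of the text, cut into pieces of a different length. The lower bound shows that these copies cannot all be merged into $\Oh(1)$ of them.

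\subsection{The Lower Bound}

Suppose that an index has $Cn\log\sigma$ bits and makes $t$ probes. We use it to compress a random text below its entropy. The message contains a random sample of the memory cells. It also contains all \emph{heavy} cells, which are those probed by unusually many patterns; there are few of them. The other cells are \emph{light}. The decoder reconstructs the text from left to right, and it can save bits in two ways.

\paragraph{Queries Answered from the Sample}
Suppose that the sample and the heavy cells suffice to answer the query formed by the last $k$ decoded symbols and the next $d$ symbols. The decoder tries all $\sigma^d$ continuations, and only a few of them are accepted. A short hint identifies the right one.

Every text position is covered by $K$ nested queries of widely separated scales. If they probe disjoint sets of light cells, then sampling at rate $p=1/(16C)$ preserves one of them with constant probability once $K\ge p^{-t}$. This compresses a constant fraction of the text at a much smaller price, which is a contradiction. There is room for roughly $\log\ell$ scales, so $(16C)^t$ must be at least roughly $\log\ell$.

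\paragraph{Queries That Meet in a Cell}
The main difficulty is that queries of different scales need not probe disjoint cells. In a compressed suffix array, for instance, many queries follow pointers to one sampled entry. Our locality lemma shows that such meetings are rare when the scales are far apart.

If one large-scale query meets many of the small-scale queries nested in it, then many of the latter reach a common light cell $c$. Take two of them that lie far apart in the text, and suppose that all light cells they probe \emph{before} $c$ are in the sample. The decoder runs the left query to learn the address $c$. Since $c$ is light, few patterns lead to it, so a short hint identifies the right query. That pattern spells out all the text between the two queries. The contents of $c$ are never needed.

For this to happen with constant probability, the earlier probes of these queries must be largely disjoint. We arrange this by choosing $c$ as the first cell that is popular with respect to a suitable threshold, selected from a rapidly decreasing sequence.

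\paragraph{Relation to Earlier Techniques}
Cell sampling goes back to Siegel~\cite{Sie04} and was developed in~\cite{PTW10,Lar12}. Its use with many disjoint recovery sets is the argument of Katz and Trevisan~\cite{KT00}. Publishing heavily probed cells is standard; see, e.g.,~\cite{PT06}. Encoding arguments that exploit several queries carrying the same information were used by Golynski~\cite{Gol09} and, for ball inheritance, by Gr{\o}nlund and Larsen~\cite{GL16}. That work and~\cite{KK26sa} are the closest to ours; both concern queries that return a position. What we add is a way to extract information from one-bit answers at many scales, and the locality lemma that separates those scales.

The anchors in the upper bound are minimizers~\cite{SWA03,RHH04}. Storing the text around each minimizer is a familiar device in $k$-mer dictionaries; see, e.g.,~\cite{Pib22}.

\section{Preliminaries}\label{sec:prelim}

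\subsection{Basic Definitions}

Logarithms are to base two unless indicated otherwise. The intervals $[a\dd b]$, $[a\dd b)$, and $(a\dd b]$ consist of integers. We write $\Sigma:=[0\dd\sigma)$ and $T(a\dd b]:=T[a+1]\cdots T[b]$. A string $P$ occurs in $T$ at \emph{offset} $i$ if $T(i\dd i+|P|]=P$.

\begin{observation}\label{ob:collision}
If $T$ is uniform in $\Sigma^n$ and $0\le i<j\le n-r$, then $T(i\dd i+r]=T(j\dd j+r]$ holds with probability exactly $\sigma^{-r}$.
\end{observation}
\begin{proof}
Reveal $T$ from left to right. Each of the $r$ symbols of $T(j\dd j+r]$ has to match a symbol that was revealed earlier.
\end{proof}

\begin{observation}\label{ob:intervals}
Every finite family of intervals has a subfamily of pairwise disjoint intervals that covers at least half of its union.
\end{observation}
\begin{proof}
Take a minimal subfamily with the same union, and sort it by left endpoints. By minimality, intervals that are not adjacent in this order are disjoint. Keep either the odd-numbered or the even-numbered intervals, whichever cover more.
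\end{proof}

\subsection{Model of Computation}

In the \emph{cell-probe model}~\cite{Yao81}, a data structure is an array of $M$ cells of $w$ bits each, and its size is $Mw$ bits. A query algorithm knows its query, reads cells adaptively, and is charged only for the cells it reads. It has no other access to the text. A randomized data structure also has a seed $\rho$, independent of the text, which is available for free during both construction and queries. Lower bounds in this model apply to the word RAM with any instruction set and any lookup tables that do not depend on the text.

Our upper bound uses the word RAM with $\Theta(\log n)$-bit words. Texts and patterns are packed, with earlier symbols in more significant bits.

\subsection{Static Dictionaries and Bitvectors}

The following results are needed only in Section~\ref{sec:upper}. In all of them, $\log U=\Oh(\log n)$.

\begin{theorem}[\cite{FKS84}]\label{th:fks}
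A map with $N$ keys, whose keys and values have $\Oh(\log n)$ bits, can be stored in $\Oh(N+1)$ words so that lookups take $\Oh(1)$ time.
\end{theorem}

\begin{theorem}[\cite{RRR07}]\label{th:rrr}
A set of $N$ elements of $[0\dd U)$ can be stored in $\log\binom{U}{N}+\Oh(N+\log\log U)$ bits so that, in $\Oh(1)$ time, one can test whether a given element belongs to the set and, if so, compute its rank in the set.
\end{theorem}

\begin{theorem}[\cite{Pat08}]\label{th:succincter}
For every constant $c$, a bitvector of length $U$ with $N$ ones can be stored in $\log\binom{U}{N}+\Oh(U/\log^cU)$ bits so that the position of the $j$th one can be found in $\Oh(1)$ time, for any given $j$.
\end{theorem}

\section{The Lower Bound}\label{sec:lower}

\subsection{Problem Definition}

Throughout this section, $k:=\lceil\ell\rceil$ and $\lambda:=\log\sigma$. Thus $\lambda\ge1$, $\log n=\ell\lambda$, and $n\le\sigma^k<\sigma n$.

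\begin{framed}
\noindent\textsc{Indexing for Existence Queries}
\begin{description}[nosep,topsep=1ex]
\item[Input:] A text $T$ from a fixed family $\Fam\subseteq\Sigma^n$.
\item[Output:] A data structure that, given a pattern $P$ with $k\le|P|\le2k$, accepts with probability at least $3/4$ if $P$ occurs in $T$, and with probability at most $1/n$ otherwise.
\end{description}
\end{framed}

The probabilities are over the seed. A solution is a \emph{$(C,t)$-index for $\Fam$} if it has $M$ cells of $w\le\log^2n$ bits, where $Mw\le Cn\lambda$, and every query makes at most $t$ probes. We prove the following.

\begin{theorem}\label{th:technical}
There is an absolute constant $\ell_0$ with the following property. Let $\ell\ge\ell_0$, let $C\ge1$ be real, let $t\ge1$ be an integer, and let $|\Fam|\ge\sigma^n/\ell$. If there is a $(C,t)$-index for $\Fam$, then $A:=(16C)^t$ satisfies
\[
  11\,A\log^3A>\log\ell .
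\]
\end{theorem}

Until the end of Section~\ref{sec:together}, we fix such an index and assume, for a contradiction, that
\begin{equation}\label{eq:assumption}
  11\,A\log^3A\le\log\ell .
\end{equation}
The text $T$ is uniform in $\Fam$ and independent of the seed $\rho$. The phrase ``for large $\ell$'' always refers to the choice of $\ell_0$.

\subsection{Scales, Blocks, and Heavy Cells}

Define
\begin{equation}\label{eq:parameters}
  K:=\lceil3A\rceil,\qquad
  \eps:=\frac1{20K^2},\qquad
  q:=\frac{\eps}{48C},\qquad
  \theta:=\frac{\eps q^t}{32t^3},\qquad
  R:=\left\lceil\frac{t}{\eps\theta^t}\right\rceil .
\end{equation}
The \emph{scales} are the $K$ integers $d_h:=\lceil\sqrt\ell\,\rceil\cdot R^h$ for $h\in[0\dd K)$.

\begin{observation}\label{ob:parameters}
We have $t,C\le\log\ell$ and $1/\eps\le\log^5\ell$. Every scale is at most $\ell$.
\end{observation}
\begin{proof}
We have $A\ge16^t\ge\max(16,2t,t^3)$ and $A\ge16C$. By~\eqref{eq:assumption}, $A\le\log\ell$. Since $K\le4A$, we obtain in turn
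\[
  1/\eps\le320A^2\le A^5,\qquad
  1/q\le A^7,\qquad
  1/\theta\le A^{8+7t}\le A^{15t},\qquad
  R\le A^{6+15t^2}\le A^{21t^2}.
\]
This proves the first two claims. As $t\le\frac14\log A$, we also get
\[
  K\log R\le84\,At^2\log A\le\tfrac{21}4A\log^3A\le\tfrac12\log\ell .
\]
Hence $R^K\le\sqrt\ell$. Since $R\ge2$, it follows that $d_{K-1}\le2\sqrt\ell\cdot R^{K-1}\le\ell$.
\end{proof}

Let $N$ be the largest multiple of $d_{K-1}$ that is at most $n-k$. Then $N\ge n-2k\ge0.99n$ for large $\ell$. For every scale $d$, partition $(k\dd k+N]$ into consecutive intervals of length $d$, called \emph{$d$-blocks}. Any two blocks are nested or disjoint. The \emph{context} of a block $B=(a\dd b]$ is $T(a-k\dd a]$, and its \emph{pattern} is
\[
  P_B:=T(a-k\dd b].
\]
The pattern of a $d$-block has length $k+d\le2k$ and occurs in $T$.

\begin{definition}[Heavy and light cells]
Fix $T$ and $\rho$. A cell is \emph{heavy} if, for some scale $d$, it is probed by the queries for more than $\sigma^{2d}$ strings in $\Sigma^{k+d}$. All other cells are \emph{light}. For a block $B$, let $\Lambda(B)$ be the set of light cells probed by the query for $P_B$.
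\end{definition}

This definition counts all strings of length $k+d$, whether or not they occur in $T$.

\begin{lemma}\label{lem:heavy}
For large $\ell$, the addresses and contents of all heavy cells can be listed in at most $n/\ell$ bits.
\end{lemma}
\begin{proof}
The queries of length $k+d$ make at most $t\sigma^{k+d}$ probes in total, so at most $t\sigma^{k-d}$ cells are heavy because of scale $d$. Summing over the scales gives at most $2t\sigma^{k-d_0}\le2tn\sigma^{1-d_0}$ heavy cells. Since $M\le Cn\lambda\le n^2$, an address together with a cell takes at most $2\log^2n=2\ell^2\lambda^2$ bits. The list thus has at most $4t\ell^2\lambda^2\sigma^{1-d_0}n$ bits. Finally, for large $\ell$,
\[
  \sigma^{d_0-1}\ge2^{d_0-1}\cdot8^{\lambda-1}\ge2^{d_0-1}\lambda^2\ge4t\ell^3\lambda^2 .\qedhere
\]
\end{proof}

\subsection{The Encoding Lemma}

We use the same compression argument twice, so we state it in general form. Let $p\in(0,1)$. Let $Z$ be a set of addresses that contains each address independently with probability $p$, independently of $T$ and $\rho$. A cell is \emph{known} if it is heavy or its address is in $Z$.

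\begin{definition}[Phrase scheme]
A \emph{phrase scheme of rate $p$} consists of two rules.
\begin{itemize}[nosep,topsep=1ex]
\item The \emph{selection rule}, given $T$, $\rho$, and $Z$, chooses pairwise disjoint intervals called \emph{phrases}, each a union of $d_0$-blocks. It assigns to every phrase $I$ a \emph{hint}, which is an integer in $[1\dd\lfloor\sigma^{|I|/2}\rfloor]$.
\item The \emph{decoding rule} recovers $T(a\dd b]$ for every chosen phrase $(a\dd b]$. It may use $\rho$, $Z$, the addresses and contents of the known cells, the endpoints $a$ and $b$, the prefix $T(0\dd a]$, and the hint.
\end{itemize}
\end{definition}

\begin{lemma}[Encoding lemma]\label{lem:encoding}
For large $\ell$, in every phrase scheme of rate $p$, the expected total length of the phrases is at most $(2pC+6/\sqrt\ell)\,n$.
\end{lemma}
\begin{proof}
Let $F$ be the total length of the phrases. We encode $T$ for a decoder that knows $\rho$ and $Z$. The message has four parts.
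\begin{enumerate}[nosep,topsep=1ex]
\item The number of heavy cells, followed by their addresses and contents. By Lemma~\ref{lem:heavy}, this takes at most $3\log n+n/\ell$ bits.
\item The contents of the cells in $Z$, in order of address. This takes $pMw\le pCn\lambda$ bits in expectation.
\item Two bits for each $d_0$-block, telling whether it lies in a phrase and whether it starts one. This takes at most $2n/\sqrt\ell$ bits.
\item All hints and all symbols outside the phrases, combined into one mixed-radix integer. There are at most $\sigma^{F/2}\sigma^{n-F}$ possible values, so $\lceil(n-F/2)\lambda\rceil$ bits suffice.
\end{enumerate}
The decoder reconstructs $T$ from left to right, applying the decoding rule to each phrase. It can also tell where each part ends. For fixed $\rho$ and $Z$, the messages therefore form a prefix-free code for $\Fam$, and their expected length is at least $\log|\Fam|\ge n\lambda-\log\ell$. Comparing the two bounds gives
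\[
  \frac{\lambda}2\,\E[F]
  \le pCn\lambda+\frac{2n}{\sqrt\ell}+\frac n\ell+3\log n+\log\ell+1
  \le pCn\lambda+\frac{3n}{\sqrt\ell}
\]
for large $\ell$, where we use $\ell\le\log n$. The claim follows because $\lambda\ge1$.
\end{proof}

\subsection{The Locality Lemma}

Fix two scales $d<D$, and let $L:=D/d\ge R$. Every $D$-block contains exactly $L$ blocks of length $d$. A light cell is \emph{$\delta$-popular} in a $D$-block if it belongs to $\Lambda(B)$ for at least $\delta L$ of these $d$-blocks $B$.

\begin{lemma}[Locality lemma]\label{lem:locality}
Let $B$ be a uniformly random $d$-block. For large $\ell$, the probability (over $T$, $\rho$, and $B$) that $\Lambda(B)$ contains a cell that is $(\eps/t)$-popular in the $D$-block containing $B$ is at most $\eps$.
\end{lemma}
\begin{proof}
Call a $d$-block \emph{marked} if it has the stated property, and let $f$ be the probability that $B$ is marked. Suppose that $f>\eps$. We construct a phrase scheme of rate $q$ that violates Lemma~\ref{lem:encoding}.

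For $j\in[0\dd t]$, let $\delta_j:=\eps\theta^j/t$. By the choice of $R$, we have $\delta_jL\ge1$ for all these $j$. Steps 1--4 concern a single $D$-block, with $T$ and $\rho$ fixed.

\begin{enumerate}[leftmargin=*]
\item \emph{Label the marked blocks.}
Let $B$ be marked, and list $\Lambda(B)$ as $c_1,c_2,\ldots$ in the order of first probes. Let $i_j$ be the least index for which $c_{i_j}$ is $\delta_j$-popular. These indices exist because $B$ is marked, and they satisfy
\[
  t\ge i_0\ge i_1\ge\cdots\ge i_t\ge1 .
\]
Hence $i_j=i_{j+1}$ for some $j\in[0\dd t)$; take the least such $j$. The \emph{label} of $B$ is $(j,c_{i_j})$, and its \emph{stem} is $\{c_1,\ldots,c_{i_j-1}\}$. The cell in the label is $\delta_j$-popular, whereas no cell in the stem is $\delta_{j+1}$-popular.

\item \emph{Discard the small classes.}
A \emph{class} is the set of marked blocks with a given label $(j,c)$. It is \emph{large} if it has at least $\eps\delta_jL/(2t^2)$ blocks. The $L$ queries make at most $tL$ probes, so at most $t/\delta_j$ cells are $\delta_j$-popular. The classes that are not large thus contain at most
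\[
  \sum_{j=0}^{t-1}\frac t{\delta_j}\cdot\frac{\eps\delta_jL}{2t^2}=\frac{\eps L}2
\]
blocks in total. By the definition of $\theta$, a large class $V$ with label $(j,c)$ satisfies
\begin{equation}\label{eq:large}
  |V|\ge16\,q^{-t}\cdot t\,\delta_{j+1}L\ge16 .
\end{equation}

\item \emph{Find two distant blocks with sampled stems.}
Let $V$ be a large class with label $(j,c)$. Let $V^-$ and $V^+$ consist of its leftmost and its rightmost $\lfloor|V|/4\rfloor\ge|V|/8$ blocks, respectively. The other blocks of $V$ are its \emph{middle} blocks; there are at least $|V|/2$ of them.

A stem has at most $t-1$ cells, and each of them belongs to fewer than $\delta_{j+1}L$ stems. Repeatedly pick a block of $V^-$, and delete it together with all blocks whose stems intersect its stem. Each round deletes at most $1+(t-1)\delta_{j+1}L\le t\,\delta_{j+1}L$ blocks. By~\eqref{eq:large}, we pick at least $2q^{-t}$ blocks, and their stems are pairwise disjoint.

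These stems do not depend on $Z$. Each is contained in $Z$ with probability at least $q^t$, independently of the others. The probability that none is contained in $Z$ is thus at most $e^{-2}$. The same holds for $V^+$. With probability at least $1-2e^{-2}>0.72$, there are therefore blocks $B^-\in V^-$ and $B^+\in V^+$ whose stems are both contained in $Z$. In this case, we call $V$ \emph{successful} and fix one such pair.

\item \emph{Turn a successful class into a candidate phrase.}
Let $b^-$ and $b^+$ be the right endpoints of $B^-$ and $B^+$, and let $I_V:=(b^-\dd b^+]$. This interval contains all middle blocks of $V$ and lies inside the $D$-block. Hence
\[
  8d\le|I_V|\le D\le k .
\]
Say that a string \emph{reaches} the cell $c$ if its query probes $c$ and all probes preceding the first probe to $c$ go to known cells. Both $P_{B^-}$ and $P_{B^+}$ reach $c$, since each earlier probe goes to a heavy cell or to the stem.

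The hint for $I_V$ has two components. The first is the number of the step in which the query for $P_{B^-}$ first probes $c$. The second is the lexicographic rank of $P_{B^+}$ among the strings in $\Sigma^{k+d}$ that reach $c$. As $c$ is light, at most $\sigma^{2d}$ such strings exist. The hint therefore takes at most $t\sigma^{2d}\le\sigma^{3d}\le\sigma^{|I_V|/2}$ values.

To decode, read $P_{B^-}$ from the last $k+d$ symbols of $T(0\dd b^-]$. Simulate its query up to the step given in the hint, which yields the address $c$. Then simulate the queries for all strings in $\Sigma^{k+d}$, as far as the known cells allow, to list those that reach $c$. The hint identifies $P_{B^+}$ in this list. Since $P_{B^+}$ ends at position $b^+$ and $|I_V|\le k$, it has $T(b^-\dd b^+]$ as a suffix.

\item \emph{Select the phrases.}
Collect the intervals $I_V$ of all successful classes in all $D$-blocks. By Observation~\ref{ob:intervals}, a disjoint subfamily covers at least half of their union. Its members are the phrases.

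The classes are pairwise disjoint, so the union contains at least half of all blocks in successful classes. By Step~2, the large classes cover at least $(f-\eps/2)N$ positions in expectation. The expected total length of the phrases is therefore at least
\[
  \frac12\cdot\frac12\cdot0.72\cdot\Big(f-\frac\eps2\Big)N
  >0.09\,\eps\cdot0.99\,n>\frac{\eps n}{12}.
\]
\end{enumerate}
On the other hand, Lemma~\ref{lem:encoding} bounds this expectation by $(\eps/24+6/\sqrt\ell)\,n$. Since $1/\eps\le\log^5\ell$, this is at most $\eps n/12$ for large $\ell$, a contradiction.
\end{proof}

For a position $x\in(k\dd k+N]$, let $B_h(x)$ denote the $d_h$-block containing $x$.

\begin{corollary}[Separation of scales]\label{cor:separation}
Let $x$ be uniform in $(k\dd k+N]$. With probability at least $19/20$ over $T$, $\rho$, and $x$, the sets $\Lambda(B_0(x)),\ldots,\Lambda(B_{K-1}(x))$ are pairwise disjoint.
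\end{corollary}
\begin{proof}
Fix $h<g$, and consider a cell shared by $\Lambda(B_h(x))$ and $\Lambda(B_g(x))$. By Lemma~\ref{lem:locality} with $d=d_h$ and $D=d_g$, the probability that there is a shared cell that is $(\eps/t)$-popular in $B_g(x)$ is at most $\eps$.

For the other cells, condition on $T$, $\rho$, and $B_g(x)$. Then $B_h(x)$ is uniform among the $d_h$-blocks inside $B_g(x)$. A cell that is not $(\eps/t)$-popular belongs to $\Lambda(B_h(x))$ with probability less than $\eps/t$, and $\Lambda(B_g(x))$ has at most $t$ cells. The two sets thus intersect with probability at most $2\eps$. A union bound over the pairs gives failure probability at most $K^2\eps=1/20$.
\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

So far, we have not used the answers to the queries. For a $d$-block $B$ with context $X$, let $\mathrm{Acc}(B)$ be the set of strings $Y\in\Sigma^d$ for which the index accepts $XY$. Call $B$ \emph{good} if the index accepts $P_B$ and $|\mathrm{Acc}(B)|\le\sigma^{d/2}$.

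\begin{lemma}\label{lem:good}
For large $\ell$, every fixed block is good with probability at least $0.7$ over $T$ and $\rho$.
\end{lemma}
\begin{proof}
Let $B$ be a $d$-block with context $X$. If $T$ were uniform in $\Sigma^n$, then Observation~\ref{ob:collision} would bound the expected number of occurrences of $X$ by $1+n\sigma^{-k}\le2$. Since $|\Fam|\ge\sigma^n/\ell$, this expectation is at most $2\ell$ for $T$ uniform in $\Fam$.

The number of strings $Y\in\Sigma^d$ for which $XY$ occurs in $T$ is at most the number of occurrences of $X$. Every other $Y$ belongs to $\mathrm{Acc}(B)$ with probability at most $1/n$, and there are at most $\sigma^d\le\sigma^\ell=n$ of them. Hence $\E|\mathrm{Acc}(B)|\le2\ell+1$. By Markov's inequality, $|\mathrm{Acc}(B)|>\sigma^{d/2}$ holds with probability at most $(2\ell+1)2^{-\sqrt\ell/2}\le1/20$. The pattern $P_B$ occurs in $T$, so it is rejected with probability at most $1/4$.
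\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:technical}]
We define a phrase scheme of rate $p:=1/(16C)$. A block $B$ is \emph{solved} if it is good and $\Lambda(B)\subseteq Z$. The phrases are the inclusion-maximal solved blocks. They are pairwise disjoint and cover all solved blocks.

Let $B=(a\dd b]$ be a phrase with context $X$. The decoder lists all $Y\in\Sigma^{b-a}$ for which the query $XY$ probes only known cells and accepts. This list contains $T(a\dd b]$. It is a subset of $\mathrm{Acc}(B)$, so it has at most $\sigma^{|B|/2}$ elements. The hint is the lexicographic rank of $T(a\dd b]$ in the list.

Let $x$ be uniform in $(k\dd k+N]$, and let $G$ be the number of good blocks among $B_0(x),\ldots,B_{K-1}(x)$. Lemma~\ref{lem:good} gives $\E[G]\ge0.7K$. Since $G\le K$, we obtain
\[
  \Pr[G\ge K/3]\ge\frac{0.7-1/3}{1-1/3}=0.55 .
\]
By Corollary~\ref{cor:separation}, with probability at least $1/2$ we have $G\ge K/3$ and, in addition, the sets $\Lambda(B_h(x))$ are pairwise disjoint. This event does not depend on $Z$.

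Fix $T$, $\rho$, and $x$ for which it occurs. The good blocks containing $x$ are then solved independently, each with probability at least $p^t=1/A$. There are at least $K/3\ge A$ of them, so one of them is solved with probability at least $1-1/e$. The expected total length of the phrases is therefore at least
\[
  \tfrac12(1-1/e)\cdot0.99\,n>0.3\,n .
\]
Lemma~\ref{lem:encoding} bounds it by $(1/8+6/\sqrt\ell)\,n$, which is smaller for large $\ell$. This contradiction shows that~\eqref{eq:assumption} is false.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that $t$ is an integer. For large $\ell$, and hence large $n$, cells of $\Oh(\log n)$ bits have at most $\log^2n$ bits. Apply Theorem~\ref{th:technical} to the family of texts for which the index works. If $A\ge\log\ell$, the claim is immediate. Otherwise,
\[
  A>\frac{\log\ell}{11\log^3A}\ge\frac{\log\ell}{11(\log\log\ell)^3},
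\]
and taking logarithms gives the claim, since $\log A=t\log(16C)$ and $\log11<4$.
\end{proof}

The bound also covers Las Vegas indexes that make at most $t$ probes in expectation. Stop each query after $\lceil4t\rceil$ probes, and reject if it has not finished. By Markov's inequality, the resulting index satisfies the error requirements of Theorem~\ref{th:main}.

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
Suppose that $\log_\sigma n=\Oh(1)$. Store the text and its suffix tree, and store the outgoing edges of each node using Theorem~\ref{th:fks}. This takes $\Oh(n\log n)=\Oh(n\log\sigma)$ bits and answers queries in $\Oh(1+m)=\Oh(1+m/\ell)$ time.

Conversely, a compact index with optimal query time has $C=\Oh(1)$ and makes $t=\Oh(1)$ probes on patterns of length at most $2\lceil\ell\rceil$. Theorem~\ref{th:main} then implies that $\ell$ is bounded.
\end{proof}

\section{Optimal Query Time for Almost All Texts}\label{sec:upper}

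In this section, $\sigma=2$ and $n$ is sufficiently large. Let $k:=\lceil\log n\rceil$ and $s:=\lceil4\log k\rceil$. Let $\Delta$ be the set of powers of two in $[s\dd2k]$. It has $\Oh(\log\log n)$ elements. The smallest, $d_{\min}$, is below $2s$, and the largest, $d_{\max}$, exceeds $k$.

\subsection{Typical Texts and Anchors}

A substring of $T$ is \emph{repeated} if it occurs at least twice. For $d\in\Delta$, let $r_d$ be the number of offsets at which a repeated substring of length $k+d$ occurs. An offset $i\in[0\dd n-k]$ is \emph{tied} if the strings $T(i+a\dd i+a+s]$ for $a\in[0\dd\lfloor k/4\rfloor]$ are not pairwise distinct. We call $T$ \emph{typical} if
\begin{enumerate}[label=(\alph*),nosep,topsep=1ex]
\item at most $n/k$ offsets are tied,
\item $\sum_{d\in\Delta}d^2r_d\le n/k$, and
\item no substring of length $3k$ is repeated.
\end{enumerate}

\begin{lemma}\label{lem:typical}
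All but an $\Oh(1/k)$ fraction of the texts in $\{0,1\}^n$ are typical.
\end{lemma}
\begin{proof}
Apply Observation~\ref{ob:collision} to a uniformly random text. The expected number of tied offsets is at most $nk^22^{-s}\le n/k^2$. Next, $\E[r_d]\le n^22^{-k-d}\le n2^{-d}$, so the sum in (b) has expectation $\Oh(ns^22^{-s})=\Oh(n/k^2)$. Markov's inequality handles (a) and (b). Condition (c) fails with probability at most $n^22^{-3k}\le1/n$.
\end{proof}

For $d\in\Delta$, let $u_d:=\min(d,\lfloor k/4\rfloor)$, and let $\prec_d$ be a total order on $\{0,1\}^s$. For a string $Y$ of length at least $k$, let $\alpha_d(Y)$ be the least $a\in[0\dd u_d)$ for which $Y(a\dd a+s]$ is smallest under $\prec_d$. This value depends only on the first $u_d+s-1\le k/2$ symbols of $Y$, so a table with $\Oh(\sqrt n)$ entries provides it in constant time. The \emph{$d$-anchors} of $T$ are the elements of
\[
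  \mathcal A_d:=\{\,i+\alpha_d(T(i\dd n]) : i\in[0\dd n-k]\,\}.
\]
If a pattern $P$ of length at least $k$ occurs at offset $i$, then $i+\alpha_d(P)\in\mathcal A_d$.

\begin{lemma}\label{lem:anchors}
If $T$ is typical, then for every $d\in\Delta$ there is an order $\prec_d$ with $|\mathcal A_d|=\Oh(n/d)$.
\end{lemma}
\begin{proof}
Choose $\prec_d$ uniformly at random. Let $i<n-k$ be an offset that is not tied. The anchors defined by $i$ and $i+1$ differ only if the smallest of the $u_d+1$ distinct strings $T(i+a\dd i+a+s]$, for $a\in[0\dd u_d]$, is the first or the last one. This has probability $2/(u_d+1)\le16/d$. Hence $\E|\mathcal A_d|\le1+n/k+16n/d=\Oh(n/d)$.
\end{proof}

\subsection{The Index}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
By Lemma~\ref{lem:typical}, it suffices to index typical texts. Fix orders $\prec_d$ as in Lemma~\ref{lem:anchors}. A pattern of length $m\ge1$ is \emph{short} if $m<k+2d_{\min}$, and \emph{long} if $m\ge k+4d_{\max}$. Otherwise, it has \emph{scale} $d$ for the unique $d\in\Delta$ with $k+2d\le m<k+4d$. The \emph{key} of a pattern $P$ of scale $d$ is $P(a\dd a+k+d]$, where $a:=\alpha_d(P)<d$. The key is well defined because $a+k+d<m$.

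\runin{Data structure}
The index has four components.
\begin{enumerate}[leftmargin=*]
\item \emph{The text and the tables.}
We store the packed text, the tables for all functions $\alpha_d$, and a table mapping each length below $k+4d_{\max}$ to its type and scale. This takes $\Oh(n)$ bits.

\item \emph{Short patterns.}
Let $k':=k+4s$, which exceeds the length of every short pattern. We form a bitvector as follows. For each $v\in\{0,1\}^{k'}$ in lexicographic order, we write one zero per occurrence of $v$ in $T$, followed by a single one. The bitvector has length $\Oh(nk^{16})$ and at most $n$ zeros. Theorem~\ref{th:succincter} with $c=16$ stores it in $\Oh(n\log k)$ bits.

Using Theorem~\ref{th:fks}, we also store every substring of the last $k'-1$ symbols of $T$, together with its number of occurrences within these symbols. There are $\Oh(k^2)$ such substrings.

\item \emph{Patterns of scale $d$, for every $d\in\Delta$.}
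Let $S_d$ be the set of strings $T(x\dd x+k+d]$ that are not repeated and satisfy $x\in\mathcal A_d$ and $x+k+d\le n$. We store $S_d$ using Theorem~\ref{th:rrr}. For nonempty $S_d$, this takes $\Oh(n)$ bits, because $|S_d|=\Oh(n/d)$ and
\[
  \log\binom{2^{k+d}}{|S_d|}\le|S_d|(d+1)+|S_d|\log\frac{en}{|S_d|}=\Oh(n).
\]
An array indexed by rank in $S_d$ holds a \emph{record} for each element. The record consists of the $d$ symbols before and the $3d$ symbols after its unique occurrence, cut off at the ends of the text, together with the two resulting lengths. A record takes $\Oh(d)$ bits, so the array takes $\Oh(n)$ bits.

A pattern of scale $d$ is \emph{exceptional} if it occurs in $T$ and its key is repeated. Such a pattern is determined by the offset of an occurrence of its key, the value $a<d$, and one of $2d$ lengths. There are thus at most $2d^2r_d$ exceptional patterns of scale $d$. We store all of them with their occurrence counts using Theorem~\ref{th:fks}. By condition (b), this takes $\Oh(n)$ bits over all scales.

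\item \emph{Long patterns.}
For every $x\in\mathcal A_{d_{\max}}$ with $x+3k\le n$, we store the pair $(T(x\dd x+3k],x)$ using Theorem~\ref{th:fks}. The keys are distinct by condition (c). There are $\Oh(n/k)$ pairs, so this takes $\Oh(n)$ bits.
\end{enumerate}
The total size is $\Oh(n\log k+n|\Delta|)=\Oh(n\log\log n)$ bits.

\runin{Queries}
Let $P$ be a pattern of length $m$.
\begin{enumerate}[leftmargin=*]
\item Suppose that $P$ is short. The strings of length $k'$ with prefix $P$ form a lexicographic range. Locating the two ones that delimit this range in the bitvector gives the number of zeros in it. This is the number of occurrences of $P$ at offsets at most $n-k'$. Every other occurrence lies within the last $k'-1$ symbols of $T$, and one lookup counts those.

\item Suppose that $P$ has scale $d$. If $P$ is exceptional, return its stored count. Otherwise, look up its key in $S_d$, and return $0$ if it is absent. If it is present, compare the parts of $P$ before and after the key with the record. These parts have fewer than $d$ and $3d$ symbols, respectively. Return $1$ if they match and $0$ otherwise.

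If a pattern that is not exceptional occurs at offset $i$, then its key is not repeated and occurs at the anchor $i+\alpha_d(P)$. The key therefore belongs to $S_d$, and the record matches. Conversely, a match exhibits an occurrence of $P$, which is unique because the key is not repeated.

\item Suppose that $P$ is long, so $m>5k$. Let $a:=\alpha_{d_{\max}}(P)<k/4$, and look up $P(a\dd a+3k]$. If $P$ occurs at offset $i$, the lookup succeeds and returns $i+a$. Hence, we return $0$ if the lookup fails. If it returns $x$, we compare $P$ with the text at offset $x-a$, one word at a time. We return $1$ if $P$ occurs there and $0$ otherwise.
\end{enumerate}
The first two cases take $\Oh(1)$ time, and the third takes $\Oh(m/\log n)$ time.
\end{proof}

\end{document}
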